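\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
{\theorembodyfont{\rmfamily}
\newtheorem{rmk}[thm]{Remark}}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\be}{{\bf e}}
\newcommand{\eps}{{\epsilon}}
\newcommand{\cL}{{\mathcal L}^*}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
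\newcommand{\cR}{{\mathcal R}}
\newcommand{\Leb}{\operatorname{Leb}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Steady quasicrystals in pattern formation: Icosahedral symmetry and existence for every small parameter value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Swift-Hohenberg equation has steady quasicrystal solutions with icosahedral symmetry in three dimensions, and with $q$-fold symmetry in the plane for each even $q\ge8$. They exist for every sufficiently small positive value of the bifurcation parameter, with a wavenumber close to the critical one. If the quasilattice is fixed in advance, then they exist for almost every small value. Their diffraction diagrams decay at a stretched exponential rate and are determined to leading order in the $\ell^1$ norm.

The main step is a bound on the number of small divisors. It rests on the fact that the resonant wavevectors cannot concentrate on an algebraic hypersurface of bounded degree.
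\end{abstract}

\section{Introduction}

Quasicrystals were discovered in an alloy with icosahedral symmetry~\cite{SBGC}, and patterns with eightfold and twelvefold symmetry were later produced in fluids~\cite{CAL,EF}. It is natural to ask whether such states occur as equilibria of a partial differential equation (PDE) with Euclidean symmetry. The usual test case is the Swift-Hohenberg equation
\begin{equation}\label{eq:SH}
\partial_tu=-(\Delta+1)^2u+\lambda u-u^3,\qquad x\in\R^d.
\end{equation}

Following Melbourne, Rademacher, Rink \& Zelik~\cite{MRRZ1}, we call $u$ a \emph{quasicrystal} if
\begin{itemize}
\item[(i)] $u(x)=\sum_{k\in\cL}a_ke^{ik\cdot x}$ with $\|u\|_1=\sum|a_k|<\infty$, for a finitely generated, relatively dense subgroup $\cL\subset\R^d$; and
\item[(ii)] the wavevectors whose amplitudes exceed some positive threshold generate a group that is not uniformly discrete.
\end{itemize}

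\paragraph{Comparison with earlier work}
The main theorem of~\cite{MRRZ1}, together with~\cite{MRRZ2}, gives \emph{time-dependent} quasicrystal solutions of~\eqref{eq:SH} whose $\ell^2$ norm is of order $\sqrt\lambda$. It applies to all $\lambda>0$ and all holohedries with $d\le9$. It does not give steady states, and it allows the $\ell^1$ norm to be unbounded in time.

Steady states involve small divisors. Iooss \& Rucklidge~\cite{IR10} constructed approximate planar solutions. Braaksma, Iooss \& Stolovitch~\cite{BIS} obtained exact ones with $q$-fold symmetry, for a set of parameters whose relative measure tends to one at the bifurcation point. This is the closest result to ours. Their method has been applied to convection~\cite{BI} and to superposed hexagonal patterns~\cite{IR22}, again with planar wavevectors. In higher dimensions, Wang~\cite{Wang} constructed spatially quasiperiodic standing waves for nonlinear Schr\"odinger equations by using the frequencies as free parameters, which icosahedral symmetry does not permit. Icosahedral equilibria have been computed numerically in a related model~\cite{SAKR}, but we know of no previous existence proof.

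Theorem~\ref{thm:SH} below goes beyond these results in two ways. First, it produces steady \emph{icosahedral} quasicrystals. Second, in the plane as well as in space, it produces steady quasicrystals for \emph{every} small $\lambda>0$, and inside the fixed spaces $\ell^1(\cL_H)$ of~\cite{MRRZ1} for \emph{almost every} small $\lambda>0$.

\paragraph{Existence of steady quasicrystals via counting of resonances}
We use a multiscale iteration in the style of Craig \& Wayne~\cite{CW} and Bourgain~\cite{Bourgain}. As in Bourgain, Goldstein \& Schlag~\cite{BGS}, Cartan's estimate takes us from one scale to the next, provided that the number of resonant sites in a box is sublinear in its diameter. For two-dimensional linear problems, such bounds have been obtained by counting lattice points near curves~\cite{BK,KS}.

For surfaces, curvature alone is not enough, because a quadric can carry too many points. The determinant method of Bombieri \& Pila~\cite{BP} and Pila \& Wilkie~\cite{PW} places the resonant sites on a few algebraic hypersurfaces of bounded degree. We show that each of these meets the resonant set in a very thin subset. The reason is that arbitrarily many spectral gaps open at complex wavevectors, whereas a hypersurface of bounded degree can follow only boundedly many of them. (For complex Bloch varieties in the periodic setting, see~\cite{KT}.) Jarn\'\i k's argument~\cite{Jarnik} then completes the count.

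Two further points need attention. A parity argument shows that resonances can be avoided by varying the wavenumber with $\lambda$ fixed. The long-wave phonon and phason modes~\cite{ER} are nearly neutral for all parameter values, and we control them by an elasticity estimate. The use of translation modes for this purpose is familiar from KAM theory for elliptic PDEs~\cite{Moser}.

\vspace{1ex}
Section~\ref{sec:ql} describes the quasilattices and lists the tools that we quote. In Section~\ref{sec:SH}, we state the main theorem and study a truncated equation. Resonances are counted in Section~\ref{sec:sing}, and the solutions are constructed in Section~\ref{sec:con}.

\section{Planar and icosahedral quasilattices}\label{sec:ql}

We treat the following two cases together.
\begin{itemize}
\item $d=2$, $H=\D_q$ with $q\ge8$ even, and $K\subset\C=\R^2$ is the set of $q$th roots of unity. Put $\F=\Q(\cos(2\pi/q))$.
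\item $d=3$, $K$ is the set of twelve vertices of a regular icosahedron inscribed in the unit sphere, and $H$ is its full symmetry group. Put $\F=\Q(\sqrt5)$.
\end{itemize}
Let $\cL=\cL_H$ be the group generated by $K$, and let $p$ be its rank. The space $\ell^1(\cL_H)$ consists of the $H$-invariant functions as in~(i). Write $|k|_*$ for the least number of elements of $K$ with sum $k$, so $|k|\le|k|_*$. The box $B(h)=\{k\in\cL:|k|_*\le h\}$ has $O(h^p)$ elements. For $\xi\in\C^d$, set $\omega(\xi)=\xi\cdot\xi-1$, where the dot product is bilinear. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Arithmetic properties}

\begin{prop}\label{prop:arith}
\begin{itemize}
\item[(a)] The unit vectors in $\cL$ are the elements of $K$. Four of them have sum zero only if they form two antipodal pairs.
\item[(b)] For $k,l\in\cL$, the number $10\,k\cdot l$ is an algebraic integer in $\F$ with conjugates $O(|k|_*|l|_*)$. The form $\operatorname{Tr}_{\F/\Q}(x\cdot x)$ is positive definite on the $\F$-span of $K$.
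\item[(c)] $\cO=\{\kappa\in\R:\kappa\cL\subset\cL\}$ is dense in $\R$. In particular, $\cL$ is dense in $\R^d$.
\end{itemize}
\end{prop}

\begin{proof}
In the plane, $\cL=\Z[e^{2\pi i/q}]$ and $2k\cdot l=k\bar l+\bar kl$. The Galois automorphisms commute with complex conjugation. This gives~(b), and Kronecker's theorem gives the first part of~(a). The second part holds for any four unit vectors in the plane. Also, $\cO\supset\Z[2\cos(2\pi/q)]$.

For the icosahedron, write $K=\{\pm k_1,\dots,\pm k_6\}$. Since $k_i\cdot k_j=\pm1/\sqrt5$ for $i\ne j$, the rational part of $|\sum m_ik_i|^2$ is $\sum m_i^2$ when $m\in\Q^6$. The five neighbours of $k_i$ have sum $\sqrt5k_i$, so $\cO\supset\Z[\sqrt5]$. All the claims follow.
\end{proof}

By taking norms, a nonzero algebraic integer in $\F$ whose conjugates are bounded by $Y$ has modulus at least $Y^{1-[\F:\Q]}$ (\emph{Liouville's inequality}). Hence, for $h\ge2$,
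\begin{equation}\label{eq:dio}
|k|\ge h^{-C}\ \text{ on } B(h)\setminus\{0\},\qquad |\omega(k)|\ge h^{-C}\ \text{ on } B(h)\setminus K.
\end{equation}
Fix a basis $k_1,\dots,k_d\in K$ of $\R^d$, and call $10\,k\cdot k_i$ the \emph{integral coordinates} of $k$. Applying Liouville's inequality to $2\times2$ minors in these coordinates, we find for $d=3$ that
\begin{equation}\label{eq:area}
\text{three noncollinear points of $B(2h)$ span an area at least $ch^{-2}$.}
\end{equation}

\begin{prop}\label{prop:sphere}
There is $C_1>0$ such that, for $h$ large and $|\Im\xi|\le1$, at most $h^{3/4}$ points $k\in B(h)$ satisfy $|\omega(\xi+k)|\le h^{-C_1}$.
\end{prop}

\begin{proof}
After a translation, one of the points is $0$ and all lie in $B(2h)$. Then $\xi$ and the points are bounded, and $|k|^2+2\xi\cdot k=O(h^{-C_1})$. Choose a maximal linearly independent subset of the points. Let $\zeta$ be the vector in its span such that $|k|^2+2\zeta\cdot k=0$ on this subset. By Cramer's rule and Liouville's inequality, $\zeta$ lies in the $\F$-span of $K$ and is within $h^{C-C_1}$ of the orthogonal projection of $\xi$ onto the complexified span.

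For $C_1$ large, Liouville's inequality forces $|k|^2+2\zeta\cdot k=0$ for all the points. If the span is $\R^d$, it also forces $|\zeta|=1$. Then $|\zeta+k|=1$, so $|k|_*$ is bounded by positivity of the trace form. If the span is a line, there are two points. Otherwise $d=3$ and the points lie on a circle of bounded radius. By~\eqref{eq:area}, an arc of angle $ch^{-2/3}$ contains at most two of them.
\end{proof}

\subsection{Analytic and semialgebraic tools}

We use the following known results.

\emph{Cartan's estimate} (\cite[Lecture~11]{Levin}, with polar coordinates when $r=2$). Let $r\in\{1,2\}$ and $z^1\in\R^r$. Suppose that $f$ is holomorphic with $|f|\le1$ on the complex ball $|z-z^1|<10\sigma$, and that $|f(z^1)|\ge e^{-m}$ with $m\ge1$. Then
\[
\Leb\{z\in\R^r:|z-z^1|\le\sigma,\ |f(z)|<e^{-\Lambda}\}\le C\sigma^re^{-c\Lambda/m}.
\]

\emph{Remez's inequality.} A nonzero polynomial $f$ of degree at most $m$ on an interval $I$ satisfies $\Leb\{x\in I:|f(x)|\le\tau\max_I|f|\}\le C|I|\tau^{1/m}$.

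\emph{Semialgebraic sets}~\cite{BPR}. The complexity of a semialgebraic set is the sum of the degrees of the polynomials defining it. In a fixed number of variables, a set of complexity $\beta\ge2$ has at most $\beta^C$ components, and its boundary and projections have complexity at most $\beta^C$. A semialgebraic function that tends to zero as $\eps\to0^+$ is $O(\eps^c)$.

\emph{The Yomdin-Gromov lemma}~\cite{BN}. For each $m$, a semialgebraic subset of $[0,1]^d$ of dimension $r$ and complexity $\beta$ is covered by the images of $C_m\beta^C$ maps $(0,1)^r\to\R^d$ with $C^m$ norm at most $C_m$.

\section{The Swift-Hohenberg equation}\label{sec:SH}

We can now state our main result.

\begin{thm}\label{thm:SH}
Let $H$, $K$ be as in Section~\ref{sec:ql}, and let $\nu>0$ be sufficiently small. There are constants $\lambda_0,C>0$ and a set $\cG$ of pairs $(\lambda,\kappa)$, with $0<\lambda<\lambda_0$, $\kappa>1$ and $1-\kappa^{-2}\le2\nu\sqrt\lambda$, such that the following hold.
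\begin{itemize}
\item[(a)] For each $(\lambda,\kappa)\in\cG$, equation~\eqref{eq:SH} has a smooth $H$-invariant steady solution $u(x)=\sum_{k\in\cL_H}a_ke^{i\kappa k\cdot x}$, where $a_k\in\R$, $|a_k|\le C\sqrt\lambda\exp(-|k|_*^{9/10})$ and
\[
\Big\|u-\sqrt{\frac{\lambda-(\kappa^2-1)^2}{3(|K|-1)}}\sum_{k\in K}e^{i\kappa k\cdot x}\Big\|_1\le C\lambda^{3/2}.
\]
\item[(b)] For every $\lambda\in(0,\lambda_0)$, the set $\{\kappa:(\lambda,\kappa)\in\cG\}$ has positive measure. Its relative measure in the interval $\nu\sqrt\lambda\le1-\kappa^{-2}\le2\nu\sqrt\lambda$ tends to one as $\lambda\to0$.
\item[(c)] For almost every $\lambda\in(0,\lambda_0)$, there is $\kappa\in\cO$ with $(\lambda,\kappa)\in\cG$. The corresponding solution lies in $\ell^1(\cL_H)$.
\end{itemize}
\end{thm}

\begin{rmk}
By~(a), the amplitudes at the wavevectors $\kappa K$ are nonzero, so the solutions are quasicrystals. Their $\ell^1$, $\ell^2$ and supremum norms are all of order $\sqrt\lambda$, with leading terms given by~(a).
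\end{rmk}

\begin{rmk}
We make no claim about stability or about the exact value $\kappa=1$. Large $\lambda$ and the other quasilattices allowed in~\cite{MRRZ1} are not covered either.
\end{rmk}

The proof occupies the rest of the paper.

\subsection{Rescaling and notation}

Let $\eps>0$ be small. For $t\in T=[1,2)\times[\nu,2\nu)$, set
\[
\lambda=\eps^2t_1,\qquad b=2\eps t_2,\qquad \kappa^{-2}=1-\tfrac12b,\qquad \mu=\lambda(1-\tfrac12b)^2-\tfrac14b^2.
\]
Then $\mu$ is of order $\eps^2$ and $\kappa^4\mu=\lambda-(\kappa^2-1)^2$. A \emph{parameter line} is a horizontal or vertical line that meets $T$. The substitution $u(x)=\kappa^2\sqrt\mu\,w(\kappa x)$ turns the steady equation into
\[
\cF(w)=sw+\mu(w^3-w)=0,\qquad s=\omega^2+b\omega.
\]
Here $w$ is identified with its amplitudes $(w_k)_{k\in\cL}$, products are convolutions, and $(sw)_k=s(k)w_k$. The linearisation with Bloch vector $\xi\in\C^d$ is the symmetric matrix
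\[
L(\xi,w)_{kl}=s(\xi+k)\delta_{kl}+\mu V_{k-l},\qquad V=3w^2-1.
\]
Replacing $\xi$ by $\xi+k$ translates the indices by $k$.

Let $\be_k$ be the standard basis vectors, let $P_h$ be restriction to $B(h)$, and write $\langle f,g\rangle=\sum f_kg_k$. For sequences and matrices we use the submultiplicative norms
\[
\|g\|_{[\gamma]}=\sum_k|g_k|e^{\gamma|k|_*},\qquad \|G\|_{[\gamma]}=\sup_k\sum_l|G_{lk}|e^{\gamma|l-k|_*}.
\]

Let $E$ be the $p$-dimensional space of homomorphisms $\phi:\cL\to\R$. By restriction, we regard $E$ as a space of odd sequences supported on $K$, with Euclidean norm $|\phi|$ and orthogonal projection $\Pi$. Write $(\phi w)_k=\phi(k)w_k$ for $k\in\cL$. This operation is a derivation, so
\begin{equation}\label{eq:ward}
L(0,w)(\phi w)=\phi\cF(w).
\end{equation}
The sequences $\phi w$ are the phonon and phason modes.

Large integers $R_0,D,A,R$, with $A\ge50$, are chosen below in this order. After that, $\eps$ is taken small depending on these and on $\nu$. For $n\ge0$, define
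\[
h_n=|\log\eps|^{2A^{n-1}},\qquad N_n=h_n^2,\qquad \gamma_n=h_n^{-2},\qquad \delta_n=e^{-h_n},\qquad \eta_{n+1}=\delta_n^{7D},
\]
and put $\gamma_n=1$ for $n<0$. The symbol $o(1)$ refers to $\eps\to0$, uniformly in $n$. We often use that $h_{n+1}=h_n^A$ and that, for fixed $c,C$, the quantities
\[
h_{n+3}^C\delta_n^c,\qquad \delta_{n+1}^c\delta_n^{-C},\qquad \delta_1^c\eps^{-C},\qquad \eps^c\delta_0^{-C}
\]
are all $o(1)$.

\subsection{The truncated equation}

Let $a=(3(|K|-1))^{-1/2}$ and let $1_K$ be the indicator sequence of $K$.

\begin{prop}\label{prop:W}
For $5\le N\le N_2$ and complex $|t|\le10$, the equation $P_N\cF(w)=0$ has an $H$-invariant solution $W^N$ supported in $B(N)$. It is holomorphic in $t$, is real for real $t$, and has the following properties.
\begin{itemize}
\item[(a)] $\|W^N-a1_K\|_{[1]}\le N^C|\mu|$, and $\|W^N-W^{N'}\|_{[1]}\le\eps^{N/5}$ for $N\le N'\le N_2$.
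\item[(b)] For fixed $N$, the solution is analytic and semialgebraic in $(\mu,b)$ near $(0,0)$. The coefficient of $\mu^i$ is supported in $B(2i+1)$. If $k_0\in K$ and $2i+1\le N$, then $W^N_{(2i+1)k_0}=(-\mu)^i(c_i+o(1))$ with $c_i>0$.
\end{itemize}
\end{prop}

\begin{proof}
Write $w=\alpha1_K+v$ with $v$ vanishing on $K$. The equations are
\begin{equation}\label{eq:LS}
v_k=-\mu(s(k)-\mu)^{-1}(w^3)_k\ \text{ on }B(N)\setminus K,\qquad (w^3)_k=\alpha\ \text{ on }K.
\end{equation}
By~\eqref{eq:dio}, $|s(k)-\mu|^{-1}\le N^C$. For bounded $\alpha$, the first equation is therefore a contraction on a ball in each norm $\|\cdot\|_{[\gamma]}$ with $1\le e^\gamma\le\eps^{-1/4}$, and $\|v\|_{[\gamma]}\le N^Ce^{3\gamma}|\mu|$. By Proposition~\ref{prop:arith}(a), the second equation becomes $3(|K|-1)\alpha^3-\alpha=O(N^C\mu)$, which has a simple root near $a$.

Taking $e^\gamma=\eps^{-1/4}$, we see that $W^N$ solves the equations for $N'$ up to an error with $[1]$-norm at most $(e\eps^{1/4})^N$. This proves~(a).

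Analyticity in~(b) follows from the implicit function theorem for the polynomial system, and the statement on supports follows inductively from~\eqref{eq:LS}. The vector $jk_0$ is a sum of at most $j$ unit vectors in only one way. Hence $c_0=a$ and $c_i=\omega((2i+1)k_0)^{-2}\sum_{i_1+i_2+i_3=i-1}c_{i_1}c_{i_2}c_{i_3}>0$.
\end{proof}

For $\zeta\in\R^d$, the linear and quadratic parts of $L(\zeta,w)-L(0,w)$ are the diagonal matrices $J_1,J_2$ with entries
\[
J_1(k)=2(2\omega(k)+b)\,k\cdot\zeta,\qquad J_2(k)=4(k\cdot\zeta)^2+(2\omega(k)+b)|\zeta|^2.
\]
Given $\phi\in E$ and a matrix $G$, define the \emph{elastic energy}
\[
\cQ(w,G)=\langle J_2\phi w,\phi w\rangle-\langle J_1\phi w,GJ_1\phi w\rangle.
\]

\begin{prop}\label{prop:G}
Let $t\in T$, $N=N_2$ and $P'=P_N-\Pi$. Then $P'L(0,W^N)P'$ has an inverse $G$ on the range of $P'$. Moreover,
\begin{itemize}
\item[(a)] $\|G\|_{[1]}\le\eps^{-R_0}$, where $R_0\ge1$ depends only on $K$;
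\item[(b)] $\cQ(W^N,G)\ge\frac12a^2b|\zeta|^2|\phi|^2$.
\end{itemize}
\end{prop}

\begin{proof}
For any $N\le N_2$, the block of $L(0,W^N)$ on $B(N)\setminus K$ is inverted by a Neumann series, and the inverse has $[1]$-norm at most $N^C$. Let $S^N$ be the Schur complement on $K$. It preserves parity. On even sequences, Proposition~\ref{prop:arith}(a) gives
\[
S^N=6a^2\mu(1_K1_K^T-I)+O(N^C\mu^2),
\]
so the inverse there is $O(\mu^{-1})$.

For odd sequences, first let $N$ be large and fixed. The truncated equation is the gradient of $\frac12\langle(s-\mu)w,\bar w\rangle+\frac14\mu(w^4)_0$ on real trigonometric polynomials. Eliminating the amplitudes outside $K$ gives a reduced potential, whose Hessian at the critical point $\alpha1_K$ is $S^N$. Evaluate it at $w_k=\alpha e^{i\vartheta_k}$, $k\in K$, with $\vartheta$ odd.

Iterating the first equation in~\eqref{eq:LS} expands the reduced potential, up to a constant, as a convergent sum over trees. A tree has $m\ge1$ vertices of valency four, and its $2m+2$ leaves carry vectors $k_i\in K$ with sum zero. At each internal edge, the sum $l$ of the leaves on one side must lie in $B(N)\setminus K$, and it contributes the positive factor $(s(l)-\mu)^{-1}$. Thus the tree contributes $(-1)^{m-1}\mu^m\cos(\sum_i\vartheta_{k_i})$ times a coefficient with a positive limit as $\eps\to0$. The Hessian in $\vartheta$ is therefore
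\[
\textstyle\sum_{m\ge1}(-\mu)^mQ_m,
\]
where $Q_m$ is a nonnegative combination of the squares $(\sum_i\vartheta_{k_i})^2$.

Let $\cR_m$ be the span of the forms $\sum_i\vartheta_{k_i}$ over all $(2m+2)$-tuples in $K$ with sum zero. These spaces increase from $\cR_0=0$. Since a relation of odd length can be doubled, some $\cR_{m_0}$ is the annihilator of $E$. Take $N\ge2m_0+2$. If an internal edge of a tree has $l\in K$, then cutting that edge shows that its form lies in $\cR_{m-1}$. Hence, for $m\le m_0$, every form outside $\cR_{m-1}$ that comes from a $(2m+2)$-tuple occurs in $Q_m$, with a coefficient bounded below.

Choose blocks of coordinates $y^1,\dots,y^{m_0}$ on the odd sequences modulo $E$ such that $y^1,\dots,y^m$ span $\cR_m$. After the substitution $y^m\mapsto\mu^{-m/2}y^m$, the Hessian converges to a block diagonal form with definite blocks. So $S^N$ has an inverse of size $O(\mu^{-m_0-1})$ on $E^\perp$.

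Proposition~\ref{prop:W}(a) and the Neumann series with weight $e^\gamma=\eps^{-1/4}$ give $S^{N_2}-S^N=O(\eps^{N/5})$. Taking $N>10(m_0+1)$ transfers the bound to the compression of $S^{N_2}$ to $E^\perp$. Part~(a) follows by block inversion.

For~(b), let $N=N_2$, $|\zeta|=|\phi|=1$ and $\Theta=\sum_{k\in K}(k\cdot\zeta)^2\phi(k)^2$. The first term of $\cQ$ is $\alpha^2(4\Theta+b)+O(N^C\mu^2)$. The sequence $J_1\phi W^N$ is even. It equals $2\alpha b(k\cdot\zeta)\phi(k)$ on $K$ and is $O(N^C\mu)$ elsewhere. By block inversion on even sequences, the second term has modulus at most $Cb^2\mu^{-1}\Theta+N^C\mu^2$, with $C$ independent of $\nu$. Since $b^2/\mu\le20\nu^2$, part~(b) holds for small $\nu$.
\end{proof}

\section{Singular wavevectors}\label{sec:sing}

This section bounds the number of resonant sites at every scale, without excluding any parameters.

Fix $t\in T$. A finite or infinite list $w_0,w_1,\dots$ of real $H$-invariant sequences is \emph{admissible} if $w_n=W^{N_n}$ for $n\le2$, each $w_n$ is supported in $B(2N_n)$, and
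\begin{equation}\label{eq:adm}
\|w_{n+1}-w_n\|_{[\gamma_{n-1}]}\le\delta_n^4.
\end{equation}
For $n=0,1$, this inequality follows from Proposition~\ref{prop:W}(a). Note that $\|w_n\|_{[\gamma_{n-2}]}\le C$. Write $L_n(\xi)=L(\xi,w_n)$.

The \emph{singular set} $\Sigma_n$ consists of those $\xi\in\C^d$ with $|\xi|\le3$ and $|\Im\xi|\le2^{-n}$ for which no $g$ supported in $B(h_n)$ satisfies
\begin{equation}\label{eq:reg}
\delta_n^2\|g\|_2^2+\|L_n(\xi)g-\be_0\|_2^2\le h_n^{-4p}.
\end{equation}
By least squares, the minimum of the left-hand side is a rational function of $(\Re\xi,\Im\xi)$ of degree $O(h_n^p)$. So $\Sigma_n$ is semialgebraic with complexity $O(h_n^p)$.

Suppose that $|\Im\xi|\le2^{-n}$ and $\xi+k\notin\Sigma_n$. Then there is a sequence $g$ supported in $k+B(h_n)$ such that
\begin{equation}\label{eq:col}
\sum_l|g_l|e^{\gamma_n|l-k|_*}\le\delta_n^{-1},\qquad \sum_l|(L_n(\xi)g-\be_k)_l|e^{\gamma_n|l-k|_*}=o(1).
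\end{equation}
Indeed, if $|\xi+k|>3$ we take $g=\be_k/s(\xi+k)$. Otherwise we translate~\eqref{eq:reg} and use the Cauchy-Schwarz inequality, noting that $L_n(\xi)g$ is supported in $k+B(5N_n)$. We call $g$ an \emph{$n$-column} at $k$. It can be taken real when $\xi$ is real.

\begin{thm}\label{thm:count}
For every admissible list and every $n\ge0$ for which $w_n$ is defined,
\begin{itemize}
\item[$(C_n)$] $\#\{k\in B(h_{n+2}):\xi+k\in\Sigma_n\}\le h_{n+2}^{3/4}$ for all $\xi\in\C^d$.
\end{itemize}
\end{thm}

The induction carries two further statements. A \emph{test} consists of a point $\xi^0\in\C^d$, real orthonormal coordinates $(z,x)\in\C^{d-1}\times\C$, and a polynomial $\Psi(z,x)$ of degree at most $D$ whose maximum modulus on the real unit ball equals $1$ and is attained on the $x$-axis.

Fix $c_0=c_0(D)\in(0,\frac1{10})$ so that $\max_{x\in[-1,1]}|\Psi(z,x)|\ge\frac12$ for every test and all complex $|z|\le2c_0$. For such $z,z'$ with $|z-z'|$ small, factorising $\Psi(z',\cdot)$ shows that
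\begin{equation}\label{eq:holder}
\begin{gathered}
\text{each root $x$ of $\Psi(z,\cdot)$ with $|x|\le3$}\\
\text{is within $C|z-z'|^{1/D}$ of a root of $\Psi(z',\cdot)$.}
\end{gathered}
\end{equation}
For $n\ge1$, the two statements are as follows.
\begin{itemize}
\item[$(A_n)$] $\Leb\{z\in\R:\xi^0+zv\in\Sigma_n\}\le\eta_n$ for all $\xi^0\in\C^d$ and all unit vectors $v\in\R^d$.
\item[$(B_n)$] For every test, $\Leb Y_n\le\eta_n$. Here $Y_n$ is the set of $z\in[-c_0,c_0]^{d-1}$ such that $\xi^0+(z,x)\in\Sigma_n$ for some complex root $x$ of $\Psi(z,\cdot)$ with $|x|\le1+2^{-n}$.
\end{itemize}

\subsection{Counting quasilattice points}

\begin{prop}\label{prop:BP}
If $D$ and then $A$ are chosen large enough, then $(A_n)$ and $(B_n)$ imply $(C_n)$.
\end{prop}

\begin{proof}
Put $h=h_{n+2}$. The exponents $C$ in this proof do not depend on $A$. After a translation, $|\xi|\le3$, and the points to be counted lie in $B(2h)$ and in $\Sigma=\{y\in\R^d:\xi+y\in\Sigma_n\}$. By $(A_n)$, they are within $\eta_n$ of $\partial\Sigma$.

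Let $M=\binom{D+d}{d}$. Apply the Yomdin-Gromov lemma to $\partial\Sigma$ with smoothness $M$, and cut the domains into cubes of side $\rho=h^{-1/100}$. This gives at most $h_n^Ch^{1/50}$ patches.

Take $M$ of the points within $\eta_n$ of one patch. Form the determinant of the values at these points of the monomials of degree at most $D$ in the integral coordinates. As in~\cite{BP}, Taylor expansion on the patch bounds it by $C(\rho^\beta+\eta_n)$. Here $\beta$ is the sum of the degrees of the $M$ lowest monomials in $d-1$ variables, so $\beta\ge cM^{d/(d-1)}$ with $c$ absolute. The determinant is also an algebraic integer with conjugates $O(h^{DM})$. Since $\beta/(DM)\to\infty$ as $D\to\infty$, we can fix $D$ so that Liouville's inequality forces it to vanish. Hence the points near each patch lie in the zero set $Z$ of a nonzero real polynomial of degree at most $D$.

Cover $\Sigma$ by boundedly many balls of radius $c_0$. On each ball, the polynomial defines a test after recentring, normalising and rotating. By $(B_n)$, every point of $Y_n$ is within $\eta_n^{1/2}$ of $\partial Y_n$. By~\eqref{eq:holder}, the points of $Z\cap\Sigma$ in the ball are within $\delta_{n-1}$ of
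\[
\Gamma=\{(z,\Re x):z\in\partial Y_n,\ \Psi(z,x)=0,\ |x|\le2\}.
\]
This set has dimension at most $d-2$ and complexity at most $h_n^C$.

If $d=2$, then $\Gamma$ is finite, and~\eqref{eq:dio} leaves at most $h_n^C$ points. If $d=3$, cover $\Gamma$ by $h_n^C$ curves of bounded $C^2$ norm, and cut their domains into intervals of length $ch^{-2/3}$. By~\eqref{eq:area}, the points near each piece are collinear. A line meets $\Sigma$ in at most $h_n^C$ intervals. Each has length at most $\eta_n$, so it contains at most one point by~\eqref{eq:dio}.

The total is at most $h_n^Ch^{1/50+2/3}$. Since $h=h_n^{A^2}$, this is less than $h^{3/4}$ for large $A$.
\end{proof}

\subsection{The first scale}

Define $F(\xi)=F(\xi,t)$ to be the determinant of the restriction of $L(\xi,W^{5R})$ to $B(R)$. In this subsection, constants may depend on $R$.

\begin{prop}\label{prop:F}
If $|F(\xi)|\ge\eps^{R/2}$, then $\xi\notin\Sigma_1$.
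\end{prop}

\begin{proof}
We may suppose that $|\xi|\le3$. By Proposition~\ref{prop:W}(b), the $(k,l)$ entry of the matrix is $O(\eps^{|k-l|_*})$. Solve $P_RL(\xi,W^{5R})g=\be_0$ on $B(R)$ by Cramer's rule. Each term in the cofactor for $g_k$ contains a path from $0$ to $k$, so $|g_k|\le C\eps^{|k|_*-R/2}$. The error outside $B(R)$ is then $O(\eps^{R/2})$. By Proposition~\ref{prop:W}(a), so is the error made in replacing $W^{5R}$ by $w_1$. Hence~\eqref{eq:reg} holds.
\end{proof}

The next result says that no hypersurface of degree at most $D$ follows the zero set of $F$ closely. Any sequence of nonzero polynomials of bounded degree has a subsequence that converges, after normalisation, to a nonzero polynomial. We call the zero set of the limit the \emph{limit set}.

\begin{prop}\label{prop:gap}
Let $R$ be large in terms of $D$. Consider a sequence $\eps\to0$, with parameters $t_\eps\in T$ and nonzero polynomials $\Psi_\eps$ of degree at most $D$. There are a subsequence and an algebraic set $X\subset\C^d$ of dimension at most $d-2$ with the following property. If zeros $\xi_\eps$ of $\Psi_\eps$ converge, along a further subsequence, to a point outside $X$, then eventually $|F(\xi_\eps,t_\eps)|\ge\eps^{R/2}$.
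\end{prop}

\begin{proof}
We pass to subsequences freely. Treating each factor separately, we may assume that $\Psi_\eps$ is irreducible. Since $F\to\prod_{k\in B(R)}\omega(\xi+k)^2$, only limit points on one of the irreducible quadrics $S=\{\omega(\xi+k)=0\}$ matter. If $S$ is not a component of the limit set of $\Psi_\eps$, we put their intersection into $X$. So suppose that it is a component.

Choose $k_0\in K$ such that $k+ik_0\in B(R)$ for $0\le i\le2D^2+4$. (If $|k|_*>R/2$, let $-k_0$ be the most frequent term in a shortest sum for $k$.) Write $\xi+k=(z,x)$ in real orthonormal coordinates with first axis $k_0$, so that $S=\{z\cdot z+x^2=1\}$.

\emph{Step 1: Comparison along $S$.}
The resultant of $\Psi_\eps$ and $\partial_x\Psi_\eps$ with respect to $x$ is a nonzero polynomial in $z$ of degree at most $D^2$. Let $X_0$ be its limit set. There is an integer $j$ with $2\le j\le D^2+2$ such that $\{z_1=-j\}\not\subset X_0$.

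Write the resultant of $\Psi_\eps$ and $y-F$ with respect to $x$ as $\sum_i\alpha_{i,\eps}(z)y^i$. Let $X_1$ be the union of the limit sets of its nonzero coefficients. Remove from $S$ the points with $x=0$, the points with $z\in X_0\cup X_1$, and the other components of the limit set of $\Psi_\eps$. Put the removed points into $X$. The remaining set $S^\circ$ is connected.

Let $\xi_\eps$ converge to a point of $S^\circ$, and take a path in $S^\circ$ starting there. For small $\eps$, the root of $\Psi_\eps(z,\cdot)$ through $\xi_\eps$ continues analytically along the path and converges to it uniformly. On this branch, $y=F$ satisfies $\sum_i\alpha_{i,\eps}(z)y^i=0$, and $|\alpha_{i,\eps}(z)|$ is comparable to the norm $\|\alpha_{i,\eps}\|$ of the polynomial. The two largest terms of a vanishing sum are comparable. So either $y=0$, or $|y|$ is comparable to one of the finitely many numbers $(\|\alpha_{i,\eps}\|/\|\alpha_{l,\eps}\|)^{1/(l-i)}$. By continuity, $|F|\le C|F(\xi_\eps)|$ along the whole path.

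\emph{Step 2: A gap at a complex wavevector.}
Choose a point of $S$ with $z_1=-j$, $x\ne0$ and $z\notin X_0$, at which $\omega(\xi+l)\ne0$ for all $l\in B(R)$ other than $k$ and $k'=k+2jk_0$. For $d=2$, the point $(-j,i\sqrt{j^2-1})$ works, as is seen by taking imaginary parts. For $d=3$, a generic point of the conic $S\cap\{z_1=-j\}$ works, because $\omega(\xi+l)-\omega(\xi+k)$ is affine and the conic spans its plane.

Through this point take a small holomorphic disc in $S$, parametrised by $z_1$, with boundary in $S^\circ$. Continue the branch along a path to the boundary and around it. The projection of the disc avoids $X_0$, so the branch extends holomorphically across. By the maximum principle, it converges uniformly to the disc.

On this branch, eliminate all sites except $k$ and $k'$. The eliminated block has determinant bounded away from zero. The Schur complement is $\left(\begin{smallmatrix}f&\chi\\ \chi&f'\end{smallmatrix}\right)$, where $f'\to\omega(\xi+k')^2=16j^2(z_1+j)^2$. By Hurwitz's theorem, $f'$ has a zero that tends to the centre of the disc. At this zero, $|F|\ge c|\chi|^2$.

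The Neumann series expresses $\chi$ as a sum over paths from $k$ to $k'$. A path with steps $l_1,\dots,l_m$ contributes $(-1)^{m-1}\prod_r\mu V_{l_r}$, divided by the diagonal entries at its intermediate sites. By Proposition~\ref{prop:W}(b), $\mu V_l=O(\mu^{\lceil|l|_*/2\rceil})$. The lowest order is therefore $\mu^j$, and it arises only when every step is a positive multiple of $2k_0$. For such steps, the same proposition gives
\[
\mu V_{2ik_0}=(-1)^{i-1}\mu^i(c'_i+o(1)),\qquad c'_i>0.
\]
The diagonal entry at $k+2ik_0$, $0<i<j$, tends to $16i^2(j-i)^2>0$. Thus all leading contributions have sign $(-1)^{j-1}$, and $|\chi|\ge c\mu^j$.

By the maximum principle, $|F|\ge c\mu^{2j}$ somewhere on the boundary. Step~1 now gives $|F(\xi_\eps)|\ge c\eps^{4D^2+8}$, which suffices for $R>8D^2+16$.
\end{proof}

\begin{prop}\label{prop:start}
Statements $(C_0)$, $(A_1)$ and $(B_1)$ hold.
\end{prop}

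\begin{proof}
If $|\omega(\xi)|\ge\delta_0^{1/4}$, then $g=\be_0/s(\xi)$ satisfies~\eqref{eq:reg} with $n=0$. So $(C_0)$ follows from Proposition~\ref{prop:sphere}.

The polynomial $z\mapsto F(\xi^0+zv)$ is monic of fixed degree. By Remez's inequality and Proposition~\ref{prop:F}, the set in $(A_1)$ has measure $O(\eps^c)$, which is less than $\eta_1$.

For $(B_1)$, we may assume that $|\xi^0|\le6$. Define $Y\supset Y_1$ in the same way as $Y_1$, with $\{|F|<\eps^{R/2}\}$ in place of $\Sigma_1$. Let $\varrho(\eps)$ be the supremum, over $t\in T$ and all these tests, of the radii of balls contained in $Y$.

We claim that $\varrho(\eps)\to0$. If not, take a sequence along which the tests converge and $Y$ contains a fixed ball, and apply Proposition~\ref{prop:gap}. Since $\dim X\le d-2$, the ball contains a point $z$ for which the limiting line $\xi^0+(z,\C)$ misses $X$. The corresponding roots $x$ are bounded, and a convergent subsequence contradicts Proposition~\ref{prop:gap}.

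The function $\varrho$ is semialgebraic, so $\varrho=O(\eps^c)$. Every point of $Y$ is within $\varrho$ of $\partial Y$, and $\partial Y$ has bounded complexity. Hence $\Leb Y=O(\eps^c)$.
\end{proof}

\subsection{The inductive step}

The following is a version of the reduction behind the matrix-valued Cartan estimate in~\cite{Bourgain,BGS}. It allows $t$ and $w$ to vary, as needed in Section~\ref{sec:con}.

\begin{prop}\label{prop:local}
Let $n\ge1$ and $h=h_{n+1}$. Suppose that $w_0,\dots,w_{n+1}$ is admissible at $t^1$ and satisfies $(C_{n-1})$. Let $|\xi^1|\le4$, $|\Im\xi^1|\le2^{-n}$, and suppose that $\xi^1+B(h/2)$ misses $\Sigma_n$. On the complex domain
\[
|\xi-\xi^1|+|t-t^1|+\|w-w_{n+1}\|_{[\gamma_n]}<\delta_{n-1}^2,\qquad \operatorname{supp}w\subset B(2N_{n+1}),
\]
there is a holomorphic function $f(\xi,t,w)$ with $|f|\le1$ such that
\begin{itemize}
\item[(a)] $|f(\xi^1,t^1,w_{n+1})|\ge\exp(-3h_nh^{3/4})$;
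\item[(b)] wherever $|f|\ge\exp(-h^{4/5})$, inequality~\eqref{eq:reg} at level $n+1$ has a solution for the matrix $L(\xi,w)$.
\end{itemize}
\end{prop}

\begin{proof}
Call $k\in B(h/2)$ bad if $\xi^1+k\in\Sigma_{n-1}$. There are $r\le h^{3/4}$ bad sites. At the centre of the domain, form the matrix $Q$ that has an $n$-column at each bad site and an $(n-1)$-column at every other site of $B(h/2)$. Keep $Q$ fixed and put $U=P_{h/2}L(\xi,w)Q$. Let $U_0$ be $U$ with its bad columns replaced by those of the identity.

We use operator norms for $\|\cdot\|_{[\gamma_n]}$. By~\eqref{eq:adm} and~\eqref{eq:col}, $\|U-I\|=o(1)$ at the centre. Across the domain, $U_0$ changes by $O(h^3\delta_{n-1})$. Hence $\|U_0-I\|\le\frac12$ and $\|U_0^{-1}U\|\le\delta_n^{-2}$ everywhere.

The matrix $U_0^{-1}U$ is block triangular, and its diagonal blocks are an identity and an $r\times r$ matrix $U_1$. Set $f=\delta_n^{2r}\det U_1$, so $|f|\le1$. At the centre, $\|U_1^{-1}\|\le3$, which gives~(a).

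By Cramer's rule, $\|U_1^{-1}\|\le r/|f|$. So $g=QU^{-1}\be_0$ satisfies $\|g\|_{[\gamma_n]}\le\delta_n^{-4}/|f|$, which in~(b) is at most $\exp(2h^{4/5})$. Also $g$ is supported in $B(h)$ and $P_{h/2}L(\xi,w)g=\be_0$. Therefore
\[
\|L(\xi,w)g-\be_0\|_1\le Ch^4\exp(2h^{4/5}-\tfrac12\gamma_nh).
\]
Since $\gamma_nh=h^{1-2/A}$, this proves~(b).
\end{proof}

Whenever we apply Cartan's estimate to such a function, the exceptional set has relative measure at most
\begin{equation}\label{eq:cartan}
C\exp(-ch_{n+1}^{1/20}/h_n)\le C\exp(-ch_n^{3/2})=o(\eta_{n+1}).
\end{equation}

\begin{pfof}{Theorem~\ref{thm:count}}
By Propositions~\ref{prop:BP} and~\ref{prop:start}, it is enough to deduce $(A_{n+1})$ and $(B_{n+1})$ from $(A_n)$, $(B_n)$ and $(C_{n-1})$. Put $h=h_{n+1}$ and $\sigma=\delta_{n-1}^{3D}$, and note that $h^p\eta_n=o(\sigma^2)$.

For $(A_{n+1})$, cut the relevant bounded part of the line into intervals of length $\sigma$. Applying $(A_n)$ to the translates of the line, we find in each interval a point $\xi^1$ such that $\xi^1+B(h/2)$ misses $\Sigma_n$. Now use Proposition~\ref{prop:local} and~\eqref{eq:cartan}.

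For $(B_{n+1})$, cut $[-c_0,c_0]^{d-1}$ into cubes with diameter between $\sigma/2$ and $\sigma$. By $(B_n)$, each cube contains a point $z^1$ such that $\xi^0+(z^1,x)+B(h/2)$ misses $\Sigma_n$ for every root $x$ of $\Psi(z^1,\cdot)$ with $|x|\le1+2^{-n}$.

Surround all roots of $\Psi(z^1,\cdot)$ by open discs of radius $\delta_{n-1}^{5/2}$. By~\eqref{eq:holder}, every root that contributes to $Y_{n+1}$ over this cube lies in one of the at most $D$ components of their union. Let $O$ be a component containing such a root. Again by~\eqref{eq:holder}, no root of $\Psi(z,\cdot)$ meets $\partial O$ for complex $|z-z^1|<10\sigma$.

Since $O$ has diameter $o(2^{-n})$, Proposition~\ref{prop:local} applies at $\xi^0+(z^1,x_i)$ for each root $x_i\in O$ of $\Psi(z^1,\cdot)$. It gives functions $f_i$, each defined for $|z-z^1|<10\sigma$ and all $x\in O$. Choose $f=\sum\beta_if_i$ with $\sum|\beta_i|\le1$ such that $|f|\ge c\exp(-3h_nh^{3/4})$ at all of these at most $D$ points. (For small $c$, each point rules out only a small fraction of the coefficients.) The product
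\[
\prod_{x\in O,\ \Psi(z,x)=0}f(\xi^0+(z,x)),
\]
taken with multiplicities, is holomorphic in $z$ and bounded by $1$. Its modulus at $z^1$ is at least $\exp(-Ch_nh^{3/4})$. Its modulus is less than $\exp(-h^{4/5})$ whenever one of the points lies in $\Sigma_{n+1}$. Applying~\eqref{eq:cartan} and summing over components and cubes gives $(B_{n+1})$.
\end{pfof}

\section{Construction of steady quasicrystals}\label{sec:con}

We now let $t$ vary. Subsection~\ref{sec:par} shows that resonances at the first scale move with the parameter. The iteration is set up in Subsection~\ref{sec:it}, the long-wave modes are treated in Subsection~\ref{sec:long}, and the proof is completed in Subsection~\ref{sec:end}.

Put $M_2=\eps^{-R_0}$ and $M_n=\delta_{n-2}^{-2}$ for $n\ge3$. For $n\ge1$, let $\theta_n=M_{n+1}^{-10}$. We say that $\xi\in\R^d$ is \emph{$n$-exceptional} if $|\xi-k|<\theta_n$ for some $k\in B(h_n)$.

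\subsection{Dependence on parameters at the first scale}\label{sec:par}

\begin{prop}\label{prop:par}
Let $R$ be large in terms of $R_0$. If $\xi\in\R^d$ is not $1$-exceptional and $\ell$ is a parameter line, then $\Leb\{t\in\ell\cap T:\xi\in\Sigma_1\}\le\eta_1$.
\end{prop}

\begin{proof}
Assume that $|\xi|\le3$ and write $\omega_k=\omega(\xi+k)$. Follow $\ell$ outside $T$ to the point with $t_1,t_2>0$ and $|t|\le3$ where $\mu=0$. There, $b=b_0$ is of order $\eps$. Close to this point we use $\mu$ as the coordinate on $\ell$. For $\mu=o(\eps^2)$, we have $b=b_0$ on a horizontal line and $b-b_0=-(2+o(1))\mu/b_0$ on a vertical line.

Let $\Lambda$ be a large constant depending on $R$. By the pigeonhole principle, there is $\mu\in[c\eps^2\theta_1^2,\eps^2\theta_1^2]$ such that none of the numbers $\eps|\omega_k|$, $\eps|\omega_k+b_0|$, $k\in B(R)$, lies in $[\mu/\Lambda,\Lambda\mu]$. Let $Z$ be the set of $k$ for which one of these two numbers is below $\mu/\Lambda$. Outside $Z$, we have $|s(\xi+k)|\ge c\Lambda\mu$. On $Z$, the ratio $s(\xi+k)/\mu$ is within $O(\Lambda^{-1})+o(1)$ of $0$ or $2$.

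Let $r(l)$ be the number of ordered pairs in $K$ with sum $l$. Up to an error $O(\Lambda^{-1})+o(1)$, the restriction of $(|K|-1)\mu^{-1}L(\xi,W^{5R})$ to $Z$ is an integer matrix. Its diagonal entries are $1$ or $2|K|-1$, and its other entries are $r(k-l)$.

Swapping the members of a pair shows that $r(k-l)$ is even unless $k-l=2k_0$ with $k_0\in K$. In that case,
\[
2|\xi+l+k_0|^2=\omega_k+\omega_l\le2\mu/\eps<2\theta_1^2,
\]
where we used $b_0>0$. This is impossible because $\xi$ is not $1$-exceptional. So the integer matrix is the identity modulo $2$. Its determinant is odd, and its inverse is bounded in terms of $R$.

For $\Lambda$ large, it follows that the restriction of $L(\xi,W^{5R})$ to $B(R)$ has an inverse of size $O(\mu^{-1})$. The sites with $|\omega_k|>R^{-C_1}$ form a block whose determinant is bounded away from zero. By Proposition~\ref{prop:sphere}, its Schur complement has dimension at most $R^{3/4}$. Hence, at this point of $\ell$,
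\[
|F|\ge c\mu^{R^{3/4}}\ge\eps^{R/4},
\]
provided that $R^{1/4}>8+80R_0$.

By Proposition~\ref{prop:W}(b), $F$ agrees on $\ell\cap\{|t|\le4\}$ with a polynomial of bounded degree, up to $O(\eps^R)$. By Remez's inequality, $|F|\ge\eps^{R/2}$ outside a set of measure $O(\eps^c)$. Now apply Proposition~\ref{prop:F}.
\end{proof}

\subsection{The iteration}\label{sec:it}

We construct sets $T=\Omega_1=\Omega_2\supset\Omega_3\supset\cdots$. For $n\ge2$, the set $\Omega_n$ is a disjoint union of \emph{$n$-cells}. These are half-open rectangles with sides between $r_n/2$ and $r_n$, where $r_n=\delta_{n-2}^3$. Let $\hat I$ denote the complex $10r_n$-neighbourhood of an $n$-cell $I$, and put $P'_n=P_{N_n}-\Pi$. There are two inductive statements.
\begin{itemize}
\item[$(S_n)$] For each $n$-cell $I$ there are $H$-invariant $w_0,\dots,w_n$, holomorphic on $\hat I$ and admissible on $I$. They satisfy~\eqref{eq:adm} and $P_{N_n}\cF(w_n)=0$ on $\hat I$, and $w_n$ varies on $\hat I$ by at most $\delta_{n-2}^{5/2}$ in the $[\gamma_{n-2}]$-norm. For $t\in I$, there is a real $H$-equivariant matrix $G_n=G_nP'_n$, with columns supported in $B(2N_n)$, such that
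\[
P'_nL_n(0)G_n=P'_n,\qquad \|G_n\|_{[\gamma_{n-2}]}\le M_n.
\]
\item[$(T_n)$] If $\xi\in\R^d$ is not $n$-exceptional, then $\Leb\{t\in\ell\cap\Omega_n:\xi\in\Sigma_n\}\le\eta_n$ for every parameter line $\ell$.
\end{itemize}
Proposition~\ref{prop:par} is $(T_1)$. Propositions~\ref{prop:W} and~\ref{prop:G}, with Cauchy's estimate, give $(S_2)$.

For $n\ge2$, we have $\frac12(\gamma_{n-2}-\gamma_{n-1})N_n\ge6h_n$. Hence
\begin{equation}\label{eq:tail}
\|(I-P_{N_n/2})g\|_{[\gamma_{n-1}]}\le\delta_n^6\|g\|_{[\gamma_{n-2}]}.
\end{equation}

\begin{prop}\label{prop:S}
Let $n\ge2$ and assume $(S_n)$ and $(T_{n-1})$. Then $\Omega_{n+1}$ can be chosen so that $(S_{n+1})$ holds, with the same $w_0,\dots,w_n$, and $\Leb(\ell\cap\Omega_n\setminus\Omega_{n+1})\le\delta_{n-2}^5$ for every parameter line $\ell$.
\end{prop}

\begin{proof}
Let $Z=B(N_{n+1})\setminus B(N_n/2)$. Subdivide the $n$-cells into rectangles of the next size. Keep a rectangle $I$ if it contains a parameter $t^1$ at which $Z$ misses $\Sigma_{n-1}$. By~\eqref{eq:dio}, no point of $Z$ is $(n-1)$-exceptional. So the measure lost on $\ell$ is at most $CN_{n+1}^p\eta_{n-1}\le\delta_{n-2}^5$.

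At $t^1$, let $Q$ have the columns of $G_n$ on $B(N_n/2)$, real $(n-1)$-columns for $\xi=0$ on $Z$, and zero columns elsewhere. By~\eqref{eq:adm},~\eqref{eq:col} and the translates of~\eqref{eq:tail},
\[
Q=QP'_{n+1},\qquad \|Q\|_{[\gamma_{n-1}]}\le\delta_{n-1}^{-1},\qquad \|P'_{n+1}L_n(0)Q-P'_{n+1}\|_{[\gamma_{n-1}]}=o(1).
\]
These properties survive averaging over $H$, so we may take $Q$ equivariant. By Cauchy's estimate, $w_n$ varies on $\hat I$ by $O(r_{n+1}/r_n)=o(\delta_{n-1}^{5/2})$. Hence the properties hold on all of $\hat I$, with the same $Q$.

By~\eqref{eq:tail}, $\|\cF(w_n)\|_{[\gamma_{n-1}]}\le\delta_n^5$. Consider $H$-invariant sequences $y$ on $B(N_{n+1})$ with $\|y\|_{[\gamma_{n-1}]}\le2\delta_n^5$. Invariant sequences are even, so $\Pi$ annihilates them. Therefore
\[
y\mapsto y-P_{N_{n+1}}\cF(w_n+Qy)
\]
is a contraction of this ball. Its fixed point is holomorphic in $t$ and real for real $t$. Set $w_{n+1}=w_n+Qy$ and $G_{n+1}=Q(P'_{n+1}L_{n+1}(0)Q)^{-1}P'_{n+1}$, where the inverse is taken on the range of $P'_{n+1}$. These satisfy $(S_{n+1})$.
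\end{proof}

\subsection{Phonons and phasons}\label{sec:long}

\begin{prop}\label{prop:long}
Let $n\ge2$, assume $(S_2),\dots,(S_n)$, and let $t\in\Omega_n$. If $k\in B(h_n)$ and $\zeta\in\R^d$ satisfies $\theta_n\le|\zeta|\le\theta_{n-1}$, then $\zeta+k\notin\Sigma_n$.
\end{prop}

\begin{proof}
First we show that
\begin{equation}\label{eq:elastic}
\cQ(w_n,G_n)\ge\tfrac14a^2b|\zeta|^2|\phi|^2.
\end{equation}
By homogeneity, we may take $|\zeta|=|\phi|=1$ here. The sequences $f_j=J_1\phi w_j$ and $y_j=G_jf_j$ are even. So $L_j(0)y_j-f_j$ vanishes on $B(N_j)$, and it is $O(\delta_j^5)$ by~\eqref{eq:tail}. By~\eqref{eq:adm} and symmetry, consecutive members of the list
\[
\langle f_{j+1},y_{j+1}\rangle,\quad \langle L_j(0)y_j,y_{j+1}\rangle,\quad \langle y_j,L_{j+1}(0)y_{j+1}\rangle,\quad \langle y_j,f_j\rangle
\]
differ by $O(\delta_j^3)$. Thus $\cQ$ changes by $O(\delta_j^3)$ at step $j$, and~\eqref{eq:elastic} follows from Proposition~\ref{prop:G}(b).

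Now drop the index $n$ from $L,G,M,P'$, and put $P=P_{N_n}$ and $J=L(\zeta)-L(0)$. Matrix norms are $[\gamma_{n-2}]$-norms. Recall that $|\zeta|\le M^{-10}$, that $M\ge\eps^{-1}$, and that $M$ exceeds any fixed power of $N_n$. The matrix $G_\zeta=G(I+P'JG)^{-1}$ satisfies
\[
P'L(\zeta)G_\zeta=P',\qquad \|G_\zeta-G\|\le M^3|\zeta|.
\]

For $\phi\in E$, let $v=\phi w_n$ and $U\phi=v-G_\zeta Jv$. By~\eqref{eq:ward}, $PL(0)v=0$. Hence $P'L(\zeta)U=0$, so $S=PL(\zeta)U$ maps $E$ to $E$. Let $|\phi|=1$, and let $\alpha$ be the value of $w_n$ on $K$. By~\eqref{eq:tail}, both $(I-P)v$ and $L(0)v$ are $O(\delta_n^5)$ in $\ell^1$. Therefore
\begin{align*}
\alpha\langle\phi,S\phi\rangle
&=\langle v,L(\zeta)U\phi\rangle+O(\delta_n^3)
=\langle Jv,v\rangle-\langle Jv,G_\zeta Jv\rangle+O(\delta_n^3)\\
&=\cQ(w_n,G)+O(M^4|\zeta|^3+\delta_n^3).
\end{align*}
In the last step we used that $\langle J_1v,v\rangle=0$ by parity. The error is $o(\eps|\zeta|^2)$. So~\eqref{eq:elastic} gives $\|S^{-1}\|\le C\eps^{-1}\theta_n^{-2}$.

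It follows that
\[
\tilde G=G_\zeta+US^{-1}\Pi(I-L(\zeta)G_\zeta)
\]
satisfies $PL(\zeta)\tilde G=P$ and $\|\tilde G\|\le M^C\theta_n^{-2}\le\delta_{n-1}^{-41}$. Let $g$ be the restriction of $\tilde G\be_k$ to $k+B(h_n)$. Then
\[
\|g\|_1\le\delta_{n-1}^{-41},\qquad \|L(\zeta)g-\be_k\|_1\le\delta_{n-1}^{-42}e^{-\gamma_{n-2}h_n}.
\]
After translation by $-k$, this gives~\eqref{eq:reg} at $\zeta+k$.
\end{proof}

\subsection{Completion of the proof}\label{sec:end}

\begin{prop}\label{prop:T}
Let $n\ge1$. Then $(T_n)$ and $(S_2),\dots,(S_{n+1})$ imply $(T_{n+1})$.
\end{prop}

\begin{proof}
Suppose that $|\xi|\le3$ and that $\xi$ is not $(n+1)$-exceptional. If some point of $\xi+B(h_{n+1}/2)$ is $n$-exceptional, then $\xi=\zeta+k$ with $k\in B(h_{n+1})$ and $\theta_{n+1}\le|\zeta|<\theta_n$. By Proposition~\ref{prop:long}, $\xi\notin\Sigma_{n+1}$ throughout $\Omega_{n+1}$.

Otherwise, let $I$ be an $(n+1)$-cell that meets $\ell$. Since $h_{n+1}^p\eta_n=o(r_{n+1})$, statement $(T_n)$ provides $t^1\in I\cap\ell$ at which $\xi+B(h_{n+1}/2)$ misses $\Sigma_n$. By Theorem~\ref{thm:count}, Proposition~\ref{prop:local} applies at $t^1$. By $(S_{n+1})$, the function $t\mapsto f(\xi,t,w_{n+1}(t))$ is defined and holomorphic on $\hat I$. Apply~\eqref{eq:cartan} on $\ell$ and sum over the cells.
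\end{proof}

\begin{pfof}{Theorem~\ref{thm:SH}(a,b)}
By Propositions~\ref{prop:S} and~\ref{prop:T}, all the statements $(S_n)$ and $(T_n)$ hold. The Borel set $\Omega=\bigcap_n\Omega_n$ satisfies
\begin{equation}\label{eq:meas}
\Leb(\ell\cap\Omega_n\setminus\Omega)\le2\delta_{n-2}^5=2r_n^{5/3}
\end{equation}
for all $n\ge2$ and every parameter line $\ell$. Let $\cG$ consist of the pairs $(\lambda,\kappa)$ with $\lambda<\lambda_0$ that arise from some $\eps$ and some $t\in\Omega$. Taking $\eps=\sqrt\lambda$, $\ell=\{t_1=1\}$ and $n=2$ in~\eqref{eq:meas} proves~(b).

For $t\in\Omega$, the sequences $w_n$ converge in $\ell^1$ to a real $H$-invariant $w$, and every component of $\cF(w)$ vanishes. By~\eqref{eq:adm}, for $n\ge2$,
\[
|(w_{n+1}-w_n)_k|\le\exp(-4h_n-|k|_*h_{n-1}^{-2})\le\delta_n\exp(-|k|_*^{9/10}).
\]
The last inequality holds because either $|k|_*^{9/10}\le h_n$ or $|k|_*^{1/10}\ge h_{n-1}^2$. Hence $|w_k|\le C\exp(-|k|_*^{9/10})$, and $u(x)=\kappa^2\sqrt\mu\,w(\kappa x)$ is a smooth steady solution. Finally, Proposition~\ref{prop:W}(a) with $N=10$ and~\eqref{eq:adm} give $\|w-a1_K\|_1\le C\eps^2$. This proves~(a).
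\end{pfof}

\begin{pfof}{Theorem~\ref{thm:SH}(c)}
It suffices to consider the countably many values $\eps^2=2^{-j}$. Let $Y$ be the set of $t_1\in[1,2)$ such that $(t_1,t_2)\in\Omega$ for some $t_2$ with $\kappa\in\cO$. It is a Borel set because $\cO$ is countable.

Fix any $t_1\in[1,2)$. By~\eqref{eq:meas}, the vertical line through $t_1$ contains a point of $\Omega$. Let $I_n$ be the $n$-cell containing this point. By Proposition~\ref{prop:arith}(c), some horizontal line with $\kappa\in\cO$ crosses $I_n$. By~\eqref{eq:meas} again, all but a proportion $4r_n^{2/3}$ of its intersection with $I_n$ lies in $\Omega$.

Thus $t_1$ lies in arbitrarily short intervals in which the relative measure of $Y$ tends to one. So $[1,2)\setminus Y$ has no density points, and it is a null set by Lebesgue's density theorem.
\end{pfof}

\end{document}
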